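# Oscillatory motions are nowhere dense in three classical 3-body problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** A solution of the 3-body problem is oscillatory if the size of the configuration is unbounded but does not tend to infinity. A conjecture of Kolmogorov and Alekseev asserts that such solutions have measure zero. We prove its Baire category counterpart in three classical models. Oscillatory motions are nowhere dense in the Sitnikov problem for every eccentricity, in the unrestricted spatial isosceles problem for all masses outside a countable set of ratios, and in the restricted planar circular problem for every mass ratio and every large Jacobi constant.

The proof gives an estimate valid for all time. If a domain of area $A$ in a Poincaré section contains no hyperbolic escape orbit, then all its orbits stay within distance $C(1+1/A)$. The conjecture on the measure remains open.

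## 1. Introduction

Chazy [4] classified the possible behaviors of three gravitating bodies as time tends to infinity. At negative energy, a solution defined for all future time stays bounded, or ejects one body, or is *oscillatory*. In the last case the size of the configuration has infinite upper limit and finite lower limit.

For every combination of past and future behavior except one, it is known whether the corresponding initial conditions have positive measure. The exception is the set of motions that oscillate in both directions of time. Alekseev [2] recorded the conjecture, which he attributed to Kolmogorov, that this set is null. See [6] for the history.

The same question can be asked for Baire category: *can oscillatory motions be dense in an open set?* The two questions are logically independent. Unbounded orbits form a $G_\delta$ set, and a null $G_\delta$ set can be residual, as the Liouville numbers are. For collision orbits, Saari proved smallness in both senses (see [16]).

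In this paper we answer the category question, in the negative, for the models in which Sitnikov, Alekseev, and Llibre and Simó found oscillatory motions.

### 1.1. Main result

**The isosceles and Sitnikov problems.** Two bodies of mass $(1-b)/2$ move symmetrically about an axis, and a body of mass $b\in[0,1)$ moves on the axis. Let $\pm q\in\mathbb R^2$ be the positions of the pair relative to the axis, and let $z$ be the signed distance from their center to the third body. Then
$$
\ddot q=-a\frac{q}{|q|^3}-b\frac{q}{R^3},\qquad \ddot z=-\frac z{R^3},\qquad a=\frac{1-b}8,\quad R=\sqrt{z^2+|q|^2}. \tag{1.1}
$$
Write $r=|q|$. The angular momentum $c=q\wedge\dot q$ and the normalized energy
$$
h=\frac{\dot r^2}2+\frac{c^2}{2r^2}-\frac ar+b\Big(\frac{\dot z^2}2-\frac1R\Big) \tag{1.2}
$$
are conserved. For $h<0$ put $e^2=1+2hc^2/a^2$, and rescale so that $h=-a^{2/3}/2$. For $e\in(0,1)$, let $M_{b,e}$ be the level set (1.2) in the variables $(r,\dot r,z,\dot z)$, and put $\rho=|z|$. The case $b=0$ is the Sitnikov problem with eccentricity $e$.

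**The restricted planar circular problem (RPC3BP).** Two primaries of masses $1-\mu$ and $\mu$, at distance $1$, rotate with angular velocity $1$. A massless body has polar coordinates $(\rho,\alpha)$ and angular momentum $G$. Put $\theta=t-\alpha$, and let $U(\rho,\theta)>0$ be the Newtonian potential. We denote by $M^{\mu,J}$ the outer part $\{\rho>2\}$ of the Jacobi level
$$
\frac{\dot\rho^2}2+\frac{G^2}{2\rho^2}-U(\rho,\theta)-G=-J. \tag{1.3}
$$
For large $J$ this set is invariant, and it contains all the unbounded orbits of the level.

In each model we distinguish four final motions as $t\to\pm\infty$:

- $H^\pm$ (hyperbolic): $\liminf\rho(t)/|t|>0$.
- $P^\pm$ (parabolic): $\rho(t)\to\infty$, but the orbit is not in $H^\pm$.
- $B^\pm$ (bounded): $\limsup\rho(t)<\infty$.
- $OS^\pm$ (oscillatory): $\liminf\rho(t)<\limsup\rho(t)=\infty$.

We write $OS=OS^+\cup OS^-$. We denote by $L$ the set of *Lagrange stable* points, those with a neighborhood on which $\sup_{t\in\mathbb R}\rho(t)$ is bounded.

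**Theorem 1.1.** *There are countable sets $\mathcal B,\mathcal E_b\subset(0,1)$ and numbers $J_*(\mu)$ for which the following holds. Let $M$ be one of*

*(a) $M_{0,e}$, with any $e\in(0,1)$;*

*(b) $M_{b,e}$, with $b\in(0,1)\setminus\mathcal B$ and $e\in(0,1)\setminus\mathcal E_b$;*

*(c) $M^{\mu,J}$, with any $\mu\in(0,1/2]$ and any $J\ge J_*(\mu)$.*

*Then $OS$ is nowhere dense in $M$. More precisely, every unbounded orbit lies in the closure of $H^-\cap H^+$, and $(H^-\cap H^+)\cup L$ is open and dense in $M$.*

Behind this theorem is a quantitative statement. By a Poincaré section we mean $\{z=0,\ \dot z>0\}$ in cases (a) and (b), and $\{\theta=\mathrm{const},\ \dot\theta>0\}$ in case (c). Each carries its invariant area.

**Theorem 1.2.** *For each $M$ as in Theorem 1.1 there is $C>0$ with the following property. If $V$ is a connected open subset of a Poincaré section and $V\cap H^+=\emptyset$, then every orbit through $V$ satisfies*
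$$
\sup_{t\in\mathbb R}\rho(t)\le C\Big(1+\frac1{\operatorname{area}(V)}\Big).
$$

In particular, no stability island reaches infinity, whatever its period or shape. The exceptional levels in (b) play no role in the full phase space.

**Corollary 1.3.** *For $b\in(0,1)\setminus\mathcal B$, the oscillatory motions are nowhere dense in the six-dimensional phase space of (1.1).*

We do not prove that $OS$ has measure zero. Theorem 1.1 shows that $OS^+$ lies in the boundary of the open set $H^+$, so a counterexample in these models would force that boundary to have positive measure. We also do not treat the general 3-body problem (see Remark 3.5).

### 1.2. Previous results: existence and size of oscillatory motions

Sitnikov [17] gave the first oscillatory motions. Alekseev [1] obtained them in the isosceles problem with a small positive third mass. Moser [15] recast the construction in terms of the parabolic manifolds of McGehee [14]. For the RPC3BP, they were found by Llibre and Simó [13] for small $\mu$, and by Guardia, Martín and Seara [8] for all $\mu$ and large $J$. See [7] for the unrestricted planar problem. Hu, Liu, Ou, Qiao and Salomão [11] study periodic and parabolic orbits on the unbounded isosceles levels. Some of their conclusions assume that the parabolic manifolds do not coincide.

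The known estimates on the size of $OS^-\cap OS^+$ are lower bounds. Gorodetski and Kaloshin [6] proved that it has full Hausdorff dimension in the Sitnikov problem and the RPC3BP, for generic parameters in certain open sets. Garrido, Martín and Paradela [5] found Newhouse domains and unbounded families of elliptic islands. As far as we know, even the fact that $OS$ has empty interior in these models has not been established before.

Birkhoff [3] and Herman [9] asked whether escaping orbits are dense in the general 3-body problem. Theorem 1.1 shows that, in the models considered here, Lagrange stability is the only obstruction to such density.

### 1.3. Main tools for the proof of Theorem 1.1

During a long excursion of the third body, the other two complete many revolutions. The number of revolutions is the symbol used by Alekseev and Moser to construct oscillatory orbits. We use it as an obstruction.

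- A single orbit with hyperbolic past and parabolic future makes this integer locally constant on the set of orbits that escape hyperbolically in neither direction.
- Hence, if one orbit in a connected set $V$ of such orbits makes an excursion with $n$ revolutions, all of them do.
- Excursions with $n$ revolutions carry flux $O(n^{-2/3})$. Area preservation therefore bounds $n$ in terms of the area of $V$.

The argument needs no hyperbolicity, and no information about the orbit between its excursions. A related idea is familiar for generic maps of compact surfaces, where a homoclinic tangle cuts a neighborhood of a saddle into small rectangles (see Xia [19]). Boundedness theorems for invariant disks were proved by Koropecki and Tal [12].

For the RPC3BP, the hyperbolic-parabolic orbit comes from the transversality theorem of [8]. For the Sitnikov problem we find it by a direct estimate. We then reach positive masses by analytic continuation, a device used for splitting problems by Moser [15] and Xia [18]. Here the continuation must allow for any number of passages through the plane of the pair.

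### 1.4. Organization of the article

Section 2 reduces the main results to three statements, which are proved in Sections 3, 4 and 5. Appendix A constructs the parabolic manifold.

## 2. Proof of the main theorem

Let $\phi^t$ be a complete smooth flow on a 3-manifold $M$ that preserves a smooth positive volume. Denote by $\sigma$ the flux of this volume through transverse surfaces. Let $\rho:M\to[0,\infty)$ be continuous, and smooth where it is positive. Define the final motions as in Section 1.1, and put
$$
K=M\setminus(H^+\cup H^-),\qquad \mathbb T=\mathbb R/2\pi\mathbb Z .
$$
We consider four hypotheses.

**(H1)** There is a smooth involution $\mathcal R$ with $\mathcal R\phi^t=\phi^{-t}\mathcal R$ and $\rho\circ\mathcal R=\rho$. For each $\rho_1$, the set $\{\rho\le\rho_1\}\setminus H^+$ has finite volume.

**(H2)** There are $\rho_0>0$ and an open set $\mathcal N\subset M$ with coordinates $(\rho,y,\theta)$ ranging over
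$$
\rho>\rho_0/2,\qquad |y|<3\rho^{-1/2},\qquad\theta\in\mathbb T .
$$
In these coordinates the volume has bounded density, $\mathcal R(\rho,y,\theta)=(\rho,-y,-\theta)$, and
$$
\dot\rho=y,\qquad \dot y=-\frac1{\rho^2}+\frac{J^2}{\rho^3}+f(\rho,E,\theta),\qquad \dot\theta=1-\frac J{\rho^2}+g(\rho,E,\theta). \tag{2.1}
$$
Here $J\ge0$ is a constant and $E=y^2/2-1/\rho+J^2/(2\rho^2)$. For some $\delta\in(0,1]$, the functions $f,g$ extend holomorphically in $(E,\theta)$ to $|E|<5/\rho$, $|\operatorname{Im}\theta|<\delta$, where
$$
|f|\le C\rho^{-4},\qquad |g|\le C(|E|+\rho^{-3}). \tag{2.2}
$$
Finally, put $\mathcal N'=\mathcal N\cap\{|y|\le2\rho^{-1/2}\}$. Every point of $M\setminus\mathcal N'$ with $\rho\ge\rho_0$ and $\dot\rho\ge0$ belongs to $H^+$.

**(H3)** On an open set containing $K\cup\mathcal N$ there is a smooth map $\vartheta$ to $\mathbb T$ with $\dot\vartheta>0$. Along each orbit in $K\setminus(P^+\cup P^-)$, its lift is unbounded in both directions of time. On $\mathcal N\cap\{y>0\}$, either $\vartheta=\theta$ or $\vartheta$ omits a value.

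**(H4)** $H^-\cap P^+\neq\emptyset$.

**Theorem 2.1.** *Assume (H1)–(H4). Then:*

*(i) The sets $H^\pm$ are open, and $\overline{H^+}=\overline{H^-}\supset P^+\cup P^-$.*

*(ii) There is $C>0$ with the following property. If $V$ is a connected open subset of a level surface of $\vartheta$ and $V\cap H^+=\emptyset$, then $\rho\le C(1+1/\sigma(V))$ along every orbit through $V$.*

**Proposition 2.2.** *Hypotheses (H1)–(H3) hold on $M^{\mu,J}$ for $J$ large. For all $b\in[0,1)$ and $e\in(0,1)$, they hold on the quotient of $M_{b,e}\setminus\{z=\dot z=0\}$ by the symmetry $(z,\dot z)\mapsto(-z,-\dot z)$. The Poincaré sections of Section 1.1 are level surfaces of $\vartheta$.*

**Theorem 2.3.** *Hypothesis (H4) holds in cases (a), (b) and (c) of Theorem 1.1, for suitable $\mathcal B$, $\mathcal E_b$ and $J_*(\mu)$.*

*Proof of Theorems 1.1 and 1.2.* The set $\{z=\dot z=0\}$ is a single periodic orbit. Removing it and passing to the quotient affects neither statement. Theorem 1.2 is then Theorem 2.1(ii).

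Let $x\notin\overline{H^+}$. Then $x\in K$ by (i). Applying (ii) to a small disk about $x$ in its level surface of $\vartheta$, we get $x\in L$. Hence $M=\overline{H^+}\cup L$.

The open sets $H^+$ and $H^-$ have the same closure, so their intersection is dense in that closure. Finally, $OS^\pm\subset\overline{H^\pm}\setminus H^\pm$, and the boundary of an open set is nowhere dense. ∎

*Proof of Corollary 1.3.* If $h\ge0$, the moment of inertia is convex by the Lagrange–Jacobi identity, so no solution oscillates. If $h<0$ and $1+2hc^2/a^2<0$, then (1.2) gives $b/R\ge-a^2/(2c^2)-h>0$, so the solution is bounded.

Suppose that $OS^+$ is dense in a nonempty open set $O$. After shrinking $O$, we may assume that $h<0$ and $e\in(0,1)$ on $O$. In this region $r$ is bounded along each orbit, and $H^+$ is open, because it consists of the orbits that enter $\{z\dot z>0,\ \dot z^2>2/|z|\}$. Thus $O\cap H^+=\emptyset$.

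The points with unbounded future form a $G_\delta$ set containing $OS^+$, so they are residual in $O$. The points with $e\in\mathcal E_b$ form a meagre set. Hence $O$ contains a point with unbounded future and $e\notin\mathcal E_b$. By Theorem 1.1 it is a limit of points of $H^+$, a contradiction. Time reversal gives the result for $OS^-$. ∎

## 3. Long excursions: proof of Theorem 2.1

### 3.1. The dynamics near infinity

The hypotheses persist when $\rho_0$ is increased and $\mathcal N$ is shrunk accordingly. We take $\rho_0$ so large that, in $\mathcal N$,
$$
-2\rho^{-2}\le\dot y\le-\tfrac12\rho^{-2},\qquad \tfrac12\le\dot\theta\le2 . \tag{3.1}
$$
Since $\dot E=yf$, the variation of $E$ along an arc in $\mathcal N\cap\{\rho\ge\rho_1\}$ on which $\rho$ is monotone is $O(\rho_1^{-3})$.

Consider an orbit starting in $\mathcal N$ with $\rho\ge\rho_0$ and $y>0$. There are three possibilities.

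- *Hyperbolic type.* It satisfies $y>2\rho^{-1/2}$ at some time before $y$ vanishes. Then it belongs to $H^+$.
- *Parabolic type.* It stays in $\mathcal N'\cap\{y>0\}$. Then $\rho\to\infty$ by (3.1), and $y\to0$, so it belongs to $P^+$.
- *Returning type.* It reaches $y=0$ inside $\mathcal N'$. There $E<0$, so $y^2\le2/\rho+O(\rho^{-3})$ on the way out and on the way back. The orbit returns to $\rho=\rho_0$ through the interior of $\mathcal N'$.

The first and third types are open conditions. Every orbit in $H^+$ satisfies $\rho>\rho_0$ and $\dot\rho>2\rho^{-1/2}$ at some time, and this condition implies hyperbolic escape. So $H^+$ is open, and so is $H^-=\mathcal RH^+$.

Let $\Sigma=\mathcal N\cap\{\rho=\rho_0,\ y>0\}$, an annulus with coordinates $(\theta,y)$. The next lemma is a form of McGehee's theorem [14]. We prove it in Appendix A.

**Lemma 3.1.** *For $\rho_0$ large, the points of parabolic type in $\Sigma$ form the graph $\Gamma=\{y=y_*(\theta)\}$ of an analytic function on $\mathbb T$.*

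Each of the two components of $\Sigma\setminus\Gamma$ has a single type. By considering $y>2\rho_0^{-1/2}$ and $y$ close to $0$, we see that points above $\Gamma$ are hyperbolic and points below $\Gamma$ are returning.

An orbit in $P^+$ is eventually of parabolic type, and then $E=O(\rho^{-3})$. Following it backwards, we find that it meets $\Gamma$. Hence $P^+\subset\overline{H^+}$.

For $w\in\Sigma$ below $\Gamma$, the *excursion* of $w$ is the arc from $w$ to its first return $w'$ to $\rho=\rho_0$. Let $\rho_m(w)$ be the maximum of $\rho$ on this arc, and let $\Theta(w)=\int\dot\theta\,dt$ be the total advance of the phase. Both are continuous. The point $\mathcal Rw'\in\Sigma$ starts an excursion with the same $\rho_m$ and $\Theta$. By (3.1),
$$
\rho^{-1}-\rho_m^{-1}\le y^2\le4(\rho^{-1}-\rho_m^{-1})
$$
along the excursion. Hence $\Theta$ is bounded when $\rho_m\le2\rho_0$, and
$$
C^{-1}\rho_m^{3/2}\le\Theta\le C\rho_m^{3/2}\qquad\text{when }\rho_m\ge2\rho_0 . \tag{3.2}
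$$
Moreover $\Theta\to0$ as $y\to0$. Continuous dependence and compactness now give
$$
\Theta(w)\to\infty\iff \operatorname{dist}(w,\Gamma)\to0 . \tag{3.3}
$$

### 3.2. Past and future escape

The following lemma is Hopf's argument [10]. Together with its time reverse, it completes the proof of Theorem 2.1(i).

**Lemma 3.2.** $H^-\subset\overline{H^+}$.

*Proof.* Otherwise there is a nonempty, relatively compact open set $W\subset H^-\setminus\overline{H^+}$. For $t_*$ large, the set
$$
A=\{x\in W:\ \phi^{-t}x\notin W\text{ for all }t\ge t_*\}
$$
has positive volume. Every orbit spends time at most $t_*$ in $A$. So, for $Q=\{\rho\le\rho_1\}\setminus H^+$,
$$
\int_0^\infty\operatorname{vol}(\phi^tA\cap Q)\,dt\le t_*\operatorname{vol}(Q)<\infty .
$$
Thus almost every $x\in A$ spends a finite future time in each of the sets $\{\rho\le\rho_1\}$.

Outside $H^+$ we have $\dot\rho\le2\rho_0^{-1/2}$ whenever $\rho\ge\rho_0$. It follows that $\rho(\phi^tx)\to\infty$ for such $x$. Then $x\in P^+\subset\overline{H^+}$, a contradiction. ∎

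### 3.3. The number of revolutions

By (H4), some point $(\theta_*,y_*(\theta_*))$ of $\Gamma$ belongs to the open set $H^-$. We take $\theta_*\in[0,2\pi)$. By (3.3) there is $\Theta_*$ such that
$$
\Theta(w)\ge\Theta_*\ \text{ and }\ \theta(w)=\theta_*\quad\Longrightarrow\quad w\in H^- .
$$
Applying this to both $w$ and $\mathcal Rw'$, we obtain
$$
w\in K,\ \ \Theta(w)\ge\Theta_*\quad\Longrightarrow\quad \theta(w)\ne\theta_*,\quad \theta(w)+\Theta(w)\ne-\theta_*\pmod{2\pi}. \tag{3.4}
$$

When $\theta(w)\ne\theta_*$, let $\tilde\theta(w)$ be its representative in $(\theta_*,\theta_*+2\pi)$. Define $\Sigma_n$ as the set of points $w\in K\cap\Sigma$ below $\Gamma$ such that $\theta(w)\ne\theta_*$ and
$$
2\pi n<\tilde\theta(w)+\Theta(w)+\theta_*<2\pi(n+1). \tag{3.5}
$$
On $\Sigma_n$ we have $2\pi(n-3)<\Theta<2\pi(n+1)$. By (3.4), every sufficiently long excursion in $K$ starts in some $\Sigma_n$.

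**Lemma 3.3.** *For $n$ large, $\Sigma_n$ is compact and relatively open in $K\cap\Sigma$. Moreover $\sigma(\Sigma_n)\le Cn^{-2/3}$, and $\vartheta$ omits a value on $\Sigma_n$.*

*Proof.* The set is relatively open because it is defined in $K\cap\Sigma$ by strict inequalities.

The bounds on $\Theta$ keep $\Sigma_n$ away from $\Gamma$ and from $\{y=0\}$. Since $K$ is closed, a limit $w$ of points of $\Sigma_n$ is a returning point of $K\cap\Sigma$ with $\Theta(w)\ge\Theta_*$. By (3.4), $\theta(w)\neq\theta_*$ and both inequalities in (3.5) remain strict. So $\Sigma_n$ is compact.

By (3.2), there is $c_0>0$ such that every excursion starting in $\Sigma_n$ crosses the annulus
$$
\{\rho=c_0n^{2/3},\ 0<y\le2\rho^{-1/2}\}.
$$
Different excursions cross it at different points. Its flux is at most $C\iint y\,dy\,d\theta\le C'n^{-2/3}$.

The last assertion follows from (H3), because $\theta\ne\theta_*$ on $\Sigma_n$. ∎

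### 3.4. Completion of the proof of Theorem 2.1

Let $V\subset\{\vartheta=\vartheta_1\}$ be as in (ii). The union of the orbits through $V$ is open and disjoint from $H^+$. By (i), it is contained in $K\setminus(P^+\cup P^-)$.

**Lemma 3.4.** *Let $n$ be large enough for Lemma 3.3. If one orbit through $V$ meets $\Sigma_n$, then $\sigma(V)\le\sigma(\Sigma_n)$.*

*Proof.* For $x\in V$ and $s\in\mathbb R$, let $\Phi(x,s)$ be the point on the orbit of $x$ at which the lift of $\vartheta$ has increased by $s$. By (H3) and the implicit function theorem, $\Phi$ is defined and smooth on all of $V\times\mathbb R$.

Suppose that $\Phi(x_0,s_0)\in\Sigma_n$, and let $\vartheta_*$ be a value omitted by $\vartheta$ on $\Sigma_n$. Let $I\ni s_0$ be the closed interval of length $2\pi$ whose endpoints satisfy $\vartheta_1+s=\vartheta_*\pmod{2\pi}$. Put
$$
V'=\{x\in V:\ \Phi(x,s)\in\Sigma_n\text{ for some }s\in I\}.
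$$
This set is nonempty. It is closed in $V$, because $I$ and $\Sigma_n$ are compact.

It is also open. Indeed, if $\Phi(x,s)\in\Sigma_n$ with $s\in I$, then $s$ is interior to $I$. The flow is transverse to $\Sigma$, so for $x'\in V$ near $x$ there is $s'$ near $s$ with $\Phi(x',s')\in\Sigma$. This point lies in $K$, and therefore in $\Sigma_n$ by Lemma 3.3. Since $V$ is connected, $V'=V$.

The set $\Sigma_n\cap\Phi(V\times I)$ is open in $\Sigma$. A point $w=\Phi(x,s)$ in it determines $s\in I$, through the value $\vartheta(w)$, and hence determines $x$. The map $w\mapsto x$ is obtained by sliding along orbits, so it is a local diffeomorphism that preserves the flux. It is onto $V$, which proves the inequality. ∎

Take an orbit through $V$. On each maximal time interval where $\rho>\rho_0$, it lies in $\mathcal N'$ and $\rho$ is strictly concave. The interval is bounded, because the orbit is parabolic in neither direction. So the interval is an excursion.

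If its height $\rho_m$ exceeds a constant independent of $V$, it starts in some $\Sigma_n$ to which Lemma 3.3 applies, and $n\ge C^{-1}\rho_m^{3/2}$ by (3.2). Lemmas 3.3 and 3.4 then give $\sigma(V)\le C/\rho_m$. This proves (ii). ∎

## 4. The models near infinity: proof of Proposition 2.2

### 4.1. The isosceles and Sitnikov problems

By (1.2), $c^2/(2r^2)-(a+b)/r\le h<0$ on $M_{b,e}$. Thus $r$ stays in a compact interval $[r_-,r_+]\subset(0,\infty)$, and the flow is complete. The only equilibrium has energy $-(a+b)^2/(2c^2)<h$, so the level is regular. The flow preserves the Liouville volume, which for $b=0$ is $dt\,dz\,d\dot z$.

**(H1).** We take $\mathcal R(r,\dot r,z,\dot z)=(r,-\dot r,z,-\dot z)$. For $b>0$, the set $\{|z|\le\rho_1\}$ is compact in $M_{b,e}$. For $b=0$, every point with $\dot z^2>2/r_-$ lies in $H^+$, because
$$
\int_0^\infty \frac{z\,dz}{(z^2+r_-^2)^{3/2}}=\frac1{r_-}.
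$$
In both cases the required volume is finite.

**(H2).** In the quotient we may assume $z>0$. Let $\mathcal N=\{z>\rho_0/2,\ |\dot z|<3z^{-1/2}\}$, $y=\dot z$ and $J=0$.

Let $h_1=\dot r^2/2+c^2/(2r^2)-a/r$ be the Kepler energy of the pair, and let $\theta$ be its mean anomaly, measured from the apocenter. Since $0<e<1$, the functions $(h_1,\theta)$ are analytic coordinates in the $(r,\dot r)$-plane near the curve $h_1=h$. Equation (1.2) reads
$$
h_1=h-b\,(E+z^{-1}-R^{-1}).
$$
For $\rho_0$ large, the implicit function theorem gives $h_1=h-bE+O(z^{-3})$ as a holomorphic function of $(E,\theta)$ on a fixed complex domain. Since $(-2h)^{3/2}=a$,
$$
f=\frac1{z^2}-\frac z{R^3}=O(z^{-4}),\qquad
\dot\theta=\frac{(-2h_1)^{3/2}}a-\frac{br}{R^3}\frac{\partial\theta}{\partial\dot r}=1+O(|E|+z^{-3}).
$$
The volume is a constant multiple of $dz\,dy\,d\theta/\dot\theta$. Points with $\dot z>2z^{-1/2}$ lie in $H^+$, because $\ddot z\ge-z^{-2}$.

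These functions are also holomorphic in $(b,e)$ near any point of $[0,1)\times(0,1)$, and the estimates are locally uniform in the parameters.

**(H3).** We take $\vartheta=2\arg(\dot z+iz)$, which is well defined on the quotient. Then
$$
\dot\vartheta=2\,\frac{\dot z^2+z^2R^{-3}}{\dot z^2+z^2}>0,
$$
and $\vartheta\in(0,\pi)$ when $z,\dot z>0$.

If $z>0$ for all large times, then $z$ is concave and hence increasing. It cannot be bounded, since then $\ddot z$ would stay below a negative constant. So an orbit that does not escape crosses $z=0$ infinitely often. The lift of $\vartheta$ increases by $2\pi$ between consecutive crossings, and is therefore unbounded.

### 4.2. The restricted planar circular problem

Equation (1.3) can be written as
$$
\dot\rho^2+(G/\rho-\rho)^2=\rho^2+2U-2J .
$$
Since $U\le1$ for $\rho\ge2$, we have $\rho^2\ge2J-2$ on $M^{\mu,J}$. For $J$ large this set is therefore invariant, the flow on it is complete, and each set $\{\rho\le\rho_1\}$ is compact. The involution $(\rho,\dot\rho,\theta,G)\mapsto(\rho,-\dot\rho,-\theta,G)$ gives (H1).

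Write $U=1/\rho+U_1$. Then $U_1=O(\rho^{-3})$ and $\nabla U_1=O(\rho^{-4})$, also for $|\operatorname{Im}\theta|<1$. Let $v$ be the inertial speed of the massless body. We claim that there is an absolute constant $\rho_*$ such that
$$
\rho\ge\rho_*,\quad\dot\rho\ge0,\quad v^2>4/\rho\quad\Longrightarrow\quad\text{the orbit is in }H^+ . \tag{4.1}
$$
Let $\rho_1$ and $E_0>1/\rho_1$ be the initial values of $\rho$ and of $E_K=v^2/2-1/\rho$. As long as $E_0/2\le E_K\le2E_0$ and $\rho\ge\rho_1$,
$$
(\rho^2/2)''=2E_K+\rho^{-1}+O(\rho^{-3})\ge E_0 .
$$
Hence $\rho^2\ge\rho_1^2+E_0t^2$ and $v^2\le6E_0$. The variation of $E_K$ is then at most $C\int v\rho^{-4}dt\le C'\rho_1^{-3}<E_0/2$. So the bounds hold for all $t\ge0$, and (4.1) follows.

**(H2).** With $y=\dot\rho$, equation (1.3) becomes
$$
G-J-\frac{G^2-J^2}{2\rho^2}=E-U_1 .
$$
For $\rho$ large and $|E|<5/\rho$, one root is holomorphic in $(E,\theta)$ and satisfies $G=J+O(|E|+\rho^{-3})$. We let $\mathcal N$ be this branch. Then (2.1) and (2.2) hold with
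$$
f=(G^2-J^2)\rho^{-3}+\partial_\rho U_1,\qquad g=-(G-J)\rho^{-2},
$$
and the volume is $d\rho\,dy\,d\theta/\dot\theta$.

The two roots add up to $2\rho^2$, so $v\ge\rho$ on the other branch. Every point outside $\mathcal N'$ with $\rho\ge\rho_0$ thus has $v^2>4/\rho$, and (4.1) gives the last part of (H2).

**(H3).** We take $\vartheta=\theta$ on the set where $\dot\theta=1-G/\rho^2$ is positive. For $J$ large, $\rho\ge\max(\rho_*,3)$ on all of $M^{\mu,J}$. A point with $G\ge\rho^2/2$ has $v\ge\rho/2$, so it lies in $H^+\cup H^-$ by (4.1) and its reverse. Therefore $\dot\theta\ge1/2$ on $K$. ∎

## 5. Existence of hyperbolic-parabolic orbits: proof of Theorem 2.3

By reversibility, (H4) is equivalent to $P^-\cap H^+\ne\emptyset$.

### 5.1. The restricted planar circular problem

We use the following result.

**Theorem 5.1** (Guardia, Martín and Seara [8, Section 2.2]). *For each $\mu\in(0,1/2]$ and every sufficiently large $J$, the two-dimensional manifolds $P^-$ and $P^+$ have a transverse intersection within the level (1.3).*

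Follow such an intersection forward until it meets $\Gamma$. There $P^-$ contains an arc of $\Sigma$ that is transverse to $\Gamma$. This arc has points above $\Gamma$, and they lie in $H^+$. This proves case (c).

### 5.2. The return map of the isosceles problem

We work in the quotient, with the section $S=\{z=0,\ \dot z>0\}$. For $b=0$ it is the cylinder $\{(t,\dot z)\in\mathbb T\times(0,\infty)\}$, where $t=0$ is the apocenter, and $\mathcal R$ acts by $t\mapsto-t$. For $b>0$ it is a bounded open subset of the $(r,\dot r)$-plane, and $\mathcal R$ acts by $\dot r\mapsto-\dot r$.

Let $D^+$ and $\gamma^+$ be the sets of points of $S$ that escape hyperbolically and parabolically, respectively, without meeting $S$ again. Put $D^-=\mathcal RD^+$ and $\gamma^-=\mathcal R\gamma^+$.

By concavity of $z$, every point with $z=\rho_0$ and $\dot z>0$ comes directly from $S$. Thus $\gamma^+$ is the image of $\Gamma$ under the backward flow. It is an analytic Jordan curve, and it depends analytically on $(b,e)$ by Appendix A. The set $D^+$ is open, and its boundary in $S$ is $\gamma^+$.

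For $b=0$, the set $D^+$ is connected, being the image of $\{z=\rho_0,\ \dot z>y_*(\theta)\}$. For $b>0$, escape requires $\dot z^2\ge2/r_+$, whereas $\dot z$ vanishes on the boundary of $S$. So the boundary of $D^+$ in the plane is $\gamma^+$, and $D^+$ is the open disk that it bounds.

The first return map
$$
T:S\setminus\overline{D^+}\to S\setminus\overline{D^-}
$$
is an area-preserving diffeomorphism, analytic in the point and in the parameters.

### 5.3. The Sitnikov problem

The next proposition proves case (a).

**Proposition 5.2.** *For $b=0$ and every $e\in(0,1)$, we have $\gamma^-\cap D^+\ne\emptyset$.*

*Proof.* Suppose not. By reversibility, $\gamma^+\cap D^-=\emptyset$ as well. The connected sets $D^\pm$ both contain all points with $\dot z$ large, and neither meets the boundary of the other. Hence $D^+=D^-$, and $\gamma^+$ is symmetric under $t\mapsto-t$.

The curve $\gamma^+$ meets the line $t=0$, since on that line small velocities return and large ones escape. By symmetry, its tangent at such a point is parallel or perpendicular to the line. If it were parallel, the curve would locally be a symmetric graph over the line, and so would lie in the line. This is impossible for an analytic Jordan curve.

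We can therefore parametrize $\gamma^+$ near this point by the launch time $\lambda$, and the launch velocity has zero derivative at $\lambda=0$.

*The variational equation.* Along these parabolic orbits, regard the time $t$ and the velocity $y$ as functions of $(z,\lambda)$. With $F(z,t)=z(z^2+r(t)^2)^{-3/2}$, they satisfy
$$
t'=1/y,\qquad (y^2/2)'=-F(z,t),
$$
where the prime denotes $\partial_z$. Put $\chi=\partial_\lambda t$ and $m=-\partial_\lambda(y^2/2)$, evaluated at $\lambda=0$. Then
$$
m'=F_t\,\chi,\qquad\chi'=m/y^3,\qquad m(0)=0,\quad\chi(0)=1. \tag{5.1}
$$
By (A.2), $m(z)\to0$ as $z\to\infty$. We show that this is impossible.

Let $\nu$ be the eccentric anomaly, so that $r=(1+e\cos\nu)/2$ and $t=\nu+e\sin\nu$. Then
$$
F_t=\kappa\,\frac{z\sin\nu}{(z^2+r^2)^{5/2}},\qquad\kappa=\frac{3e}4<\frac34 .
$$
Since $y^2/2=\int_z^\infty F$ and $0<r<1$,
$$
2(1+z^2)^{-1/2}\le y^2\le2/z . \tag{5.2}
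$$
Integrating $t'=1/y$ and using Jensen's inequality, we get
$$
\frac{\sqrt2}3z^{3/2}\le t\le\frac z{\sqrt2}\Big(1+\frac{z^2}3\Big)^{1/4}.
$$

*The range $z\le3$.* Here $t\le z<\pi$. So $t/2\le\nu\le t$ and $F_t\ge0$. By (5.1), $m$ is nondecreasing and $\chi\ge1$.

For $1/2\le z\le2$, put $x=z^{3/2}/(3\sqrt2)\le2/3$. Then $x\le\nu\le2$, so $\sin\nu\ge\sin x\ge z^{3/2}/5$. Hence
$$
F_t\ge\frac\kappa5\Big(\frac z{1+z^2}\Big)^{5/2}\ge\frac\kappa5\Big(\frac25\Big)^{5/2}\ge\frac\kappa{50}
$$
on this interval. It follows that $m_3:=m(3)\ge3\kappa/100$.

*The range $z\ge3$.* Here $|F_t|\le\kappa z^{-4}$. By (5.2) and Jensen's inequality,
$$
\int_0^zy^{-3}\le2^{-3/2}z\Big(1+\frac{z^2}3\Big)^{3/4}\le3^{-3/2}z^{5/2}.
$$
As long as $0\le m\le2m_3$, we thus have $1\le\chi\le1+2\cdot3^{-3/2}m_3z^{5/2}$, and
$$
|m(z)-m_3|\le\kappa\int_3^\infty\big(s^{-4}+2\cdot3^{-3/2}m_3s^{-3/2}\big)\,ds
=\frac\kappa{81}+\frac{4\kappa}9m_3\le\frac56m_3 .
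$$
So these bounds hold for all $z\ge3$, and $m\ge m_3/6>0$ there. This contradicts $m\to0$. ∎

### 5.4. Positive masses

Let $b>0$. We call $(b,e)$ *degenerate of order $k\ge0$* if $T^k$ is defined on $\gamma^-$ and $T^k\gamma^-\subset\gamma^+$. In that case
$$
T^j\overline{D^-}\cap\overline{D^+}=\emptyset\quad(0\le j<k),\qquad T^kD^-=D^+ . \tag{5.3}
$$
To see this, argue by induction on $j$. The closed disk $T^j\overline{D^-}$ has the same area as $D^+$, and for $j<k$ its boundary misses the connected set $\overline{D^+}$. By equality of areas it cannot contain $\overline{D^+}$ in its interior, so the two are disjoint. For $j=k$, the two disks have the same boundary.

**Lemma 5.3.** *Suppose that for some $k$, each $w\in\gamma^-$ satisfies $T^{j(w)}w\in\gamma^+$ with $0\le j(w)\le k$. Then $j$ is constant, so $(b,e)$ is degenerate of some order at most $k$.*

*Proof.* Let $j_0$ and $j_1$ be the least and greatest values of $j$, and suppose that $j_0<j_1$. The map $T^{j_0}$ is defined on all of $\gamma^-$, so $\{j=j_0\}$ is a nonempty proper closed subset of $\gamma^-$. Take an open arc $\beta$ in its complement with an endpoint in it. Then $T^{j_0}\beta$ is a path of returning points that converges to a point of $\gamma^+$.

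Consider the excursions of the points of this path. Their initial phase converges, while $\Theta\to\infty$ continuously, by (3.3). So their final phase takes every value infinitely often. By (3.3) again, their endpoints accumulate at every point of $\mathcal R\Gamma$. Hence $T^{j_0+1}\beta$ accumulates at every point of $\gamma^-$.

Choose $w_1\in\gamma^-$ with $j(w_1)=j_1$. The map $T^{j_1}$ is defined near $w_1$. Therefore $j\ge j_0+1+j_1$ at some point of $\beta$, a contradiction. ∎

**Lemma 5.4.** *If (H4) fails, then $(b,e)$ is degenerate.*

*Proof.* The sets $T^jD^-$ are pairwise disjoint for as long as they are defined, and $S$ has finite area. So there is a least $k$ for which $T^kD^-$ meets $\overline{D^+}$. This connected set misses $\gamma^+$, because (H4) fails. Hence $T^kD^-\subset D^+$.

By continuity, each point of $\gamma^-$ reaches $\overline{D^+}$ in at most $k$ steps. It cannot land in $D^+$, because $P^-\cap H^+=\emptyset$. Lemma 5.3 now applies. ∎

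**Lemma 5.5.** *Let $\Lambda\subset(0,1)^2$ be an open line segment, and let $Z_k$ be the set of its points that are degenerate of order $k$. Then either $Z_k=\Lambda$ or $Z_k$ is countable.*

*Proof.* We show that every accumulation point $p_0\in\Lambda$ of $Z_k$ is interior to $Z_k$. The accumulation points then form an open and closed subset of $\Lambda$, which gives the lemma.

Let $w\in\gamma^-$ at the parameter $p_0$. If $T^jw\in D^+$ for some $j\le k$, the same would hold for the continuation of $w$ at all nearby parameters. This is impossible at points of $Z_k$. If no $T^jw$ with $j<k$ lies in $\gamma^+$, then $T^k$ is defined near $(w,p_0)$, and $T^kw\in\gamma^+$ by continuity. So, by Lemma 5.3, $p_0$ is degenerate of some order $l\le k$.

By (5.3), $T^lD^-$ meets $D^+$ at $p_0$. It therefore does so at nearby points of $Z_k$, and (5.3) at those points forces $l=k$.

For $p$ near $p_0$, parametrize $\gamma^-$ analytically by $\xi\in\mathbb T$. Follow each point through $k$ returns, and then to $\Sigma$. The value of $y-y_*(\theta)$ at the arrival point is analytic in $(\xi,p)$. It vanishes for all $\xi$ when $p\in Z_k$, and so it vanishes identically. Thus $p_0$ is interior to $Z_k$. ∎

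*Proof of Theorem 2.3, case (b).* The orbit of Proposition 5.2 leaves $\mathcal R\Gamma$, crosses $z=0$ once, and enters the open set $\{z\dot z>0,\ \dot z^2>2/|z|\}$ after a finite time. The equations and $\Gamma$ depend continuously on $b\ge0$. So $\gamma^-\cap D^+\ne\emptyset$ for $e=1/2$ and all small $b>0$, and these parameters are not degenerate.

Apply Lemma 5.5, for each $k$, to the segment $(0,1)\times\{1/2\}$. It follows that
$$
\mathcal B=\{b\in(0,1):\ (b,1/2)\text{ is degenerate}\}
$$
is countable. For $b\notin\mathcal B$, the same lemma on $\{b\}\times(0,1)$ shows that
$$
\mathcal E_b=\{e\in(0,1):\ (b,e)\text{ is degenerate}\}
$$
is countable. Lemma 5.4 gives (H4) for all the remaining parameters. ∎

## Appendix A. The parabolic manifold

We prove Lemma 3.1, together with the facts about derivatives and parameters used in Section 5.

Put $Y(\rho)=2/\rho-J^2/\rho^2$, so that $y^2=Y+2E$. On an outgoing orbit, take $\rho$ as the independent variable and write
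$$
\theta=\xi+\int_{\rho_0}^\rho\frac{1-Js^{-2}}{\sqrt{Y(s)}}\,ds+u(\rho),
$$
where $\xi$ is a constant. Equations (2.1) become $E'=f$ and $u'=Q$, with
$$
Q=\frac{1-J\rho^{-2}+g}{\sqrt{Y+2E}}-\frac{1-J\rho^{-2}}{\sqrt Y}.
$$
If $|E|\le\rho^{-11/4}$ and $|\operatorname{Im}\theta|<\delta$, then (2.2) gives
$$
|Q|\le C(\rho^{3/2}|E|+\rho^{-5/2})\le C'\rho^{-5/4}.
$$

Consider the Banach space of continuous complex pairs $(E,u)$ on $[\rho_0,\infty)$ with norm $\max\{\sup\rho^{11/4}|E|,\ \sup|u|\}$, and the operator
$$
(E,u)\longmapsto\Big(-\int_\rho^\infty f,\ -\int_\rho^\infty Q\Big). \tag{A.1}
$$
For $|\operatorname{Im}\xi|<\delta/2$, this operator is holomorphic on the open ball of radius $\delta/2$, and its values have norm at most $C\rho_0^{-1/4}$. By Cauchy's estimates, for $\rho_0$ large it is a contraction of the closed ball of radius $\delta/4$.

Its fixed point is holomorphic and $2\pi$-periodic in $\xi$, and real for real $\xi$. From (2.2), (A.1) and Cauchy's estimates, for real $\xi$,
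$$
|E|+|\partial_\xi E|\le C\rho^{-3},\qquad|\partial_\xi u|\le\tfrac12 . \tag{A.2}
$$
Each such fixed point is an orbit of parabolic type.

Conversely, on an orbit of parabolic type starting in $\Sigma$ we have $E\to0$. Hence $E=-\int_\rho^\infty f=O(\rho^{-3})$, and $Q$ is integrable. Choosing $\xi$ so that $u\to0$, we see that the orbit is the fixed point of (A.1) in the ball of radius $\delta/4$.

By (A.2), the map $\xi\mapsto\theta(\rho_0)=\xi+u(\rho_0)$ is an analytic diffeomorphism of $\mathbb T$. So the points of parabolic type in $\Sigma$ form an analytic graph. If $f$ and $g$ depend holomorphically on parameters, with (2.2) uniform, then so does the fixed point, and $\Gamma$ depends analytically on the parameters. ∎

**Remark 3.5** (on the dimension). Property (3.4) uses that $\Sigma$ is an annulus, so that one segment of escaping points cuts a collar of $\Gamma$. With more degrees of freedom the parabolic manifold has higher dimension, and a single hyperbolic-parabolic orbit no longer makes the number of revolutions locally constant. This is why the proof does not extend as it stands to the general 3-body problem.
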